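\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=21mm]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\let\eps\varepsilon
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\area}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\cen}{cen}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title{The Santal\'o inequality for the Holmes-Thompson boundary area}
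\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in all sufficiently large dimensions, the Holmes-Thompson area of the boundary of a convex body, measured in the norm that the body defines about its Santal\'o point, is at most the area of the Euclidean sphere. Equality holds only for ellipsoids. The inequality fails in dimensions $2$ to $5$. For an arbitrary convex body in an arbitrary normed space, we also determine when the Santal\'o point is unique, and we characterize it by a first variation formula.
\end{abstract}
\maketitle

\section{Introduction}

Santal\'o's work \cite{San49} on the function $x\mapsto|(K-x)^\circ|$, for a convex body $K\subset\R^n$, has two parts. First, this function has a unique minimizer in $\inter K$, characterized by the vanishing of the centroid of the polar body. Second, the minimum obeys the Blaschke-Santal\'o inequality
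\[
|K|\min_x|(K-x)^\circ|\le\eps_n^2,
\]
which is an equality for ellipsoids. Here $\eps_n$ is the volume of the Euclidean unit ball $\BB$, and throughout $n\ge2$.

Balacheff, Solanes and Tzanev \cite{BST} carried the first part over to boundary areas. Let $\area_K(\partial B)$ be the Holmes-Thompson area of the boundary of a convex body $B$ in the possibly asymmetric norm with unit ball $K$. They showed that
\[
F(x)=\area_{K-x}(\partial B),\qquad x\in\inter K,
\]
is convex and proper, and they called its minimizers \emph{Santal\'o points}. They proved uniqueness when $B$ is of class $C^1$ and when $B=K$, and gave criteria for strict convexity. They also computed the first variation of $F$ when $\partial B$ is smooth and positively curved.

For $B=K$ the minimum of $F$ is an affine invariant of $K$. Our main result gives its sharp upper bound, and so supplies the second part of the theory in high dimensions.

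\begin{theorem}\label{th:main}
There is an integer $n_0$ such that for every $n\ge n_0$ and every convex body $K\subset\R^n$,
\[
\min_{x\in\inter K}\area_{K-x}(\partial K)\le n\eps_n ,
\]
with equality if and only if $K$ is an ellipsoid.
\end{theorem}

If $K=-K$, the minimum is attained at the origin. Thus \emph{among all normed spaces of dimension $n\ge n_0$, Euclidean space is the only one whose unit sphere has maximal Holmes-Thompson area}. The problem of bounding this area goes back to \cite{HT79}; see \cite[Chapter 6]{Tho96} and \cite[Section 6.2]{AT04}. In the plane the maximum is $8$, by Go\l\k{a}b's theorem. To our knowledge, no sharp upper bound was known for any $n\ge3$. The general bound in these references is $2n\eps_{n-1}$, which comes from the Busemann area and exceeds $n\eps_n$ by a factor of order $\sqrt n$.

Some restriction on the dimension is necessary, since a cylinder violates the inequality for $2\le n\le5$ (Remark \ref{rem:cyl}). We have not computed $n_0$, and we do not know whether one can take $n_0=6$.

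We also remove all regularity assumptions from the results of \cite{BST}. Denote by $\pi_u$ the orthogonal projection onto $u^\perp$, by $S_B$ the surface area measure of $B$, and by $\Pi B$ its projection body.

\begin{theorem}\label{th:unique}
Let $B,K\subset\R^n$ be convex bodies. The minimizers of $F$ form a point or a segment. Two distinct points $x_1,x_2\in\inter K$, with $e=(x_2-x_1)/|x_2-x_1|$, are both minimizers if and only if
\begin{enumerate}
\item[(i)] $\pi_ex_1$ is the classical Santal\'o point of $\pi_eK$, and
\item[(ii)] $\pi_e(K\cap(x+u^\perp))=\pi_eK$ for $x\in\{x_1,x_2\}$ and all $u\in\supp S_B$.
\end{enumerate}
In particular, the minimizer is unique if $\supp S_K\subset\supp S_B\cup(-\supp S_B)$.
\end{theorem}

The last condition covers both uniqueness theorems of \cite{BST}, because $S_B$ has full support when $B$ is $C^1$.

\begin{theorem}\label{th:variation}
Let $B,K\subset\R^n$ be convex bodies with $0\in\inter K$. Write $h=h_K$, and consider the compact convex set
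\[
\mathcal C=\int_{\Sp}\left(\frac{n\,h_{\Pi B}(\nabla h(\theta))}{h(\theta)^{n+1}}\,\theta-\frac{\partial h_{\Pi B}(\nabla h(\theta))}{h(\theta)^n}\right)d\theta ,
\]
where $\partial$ is the subdifferential and sets are integrated through their support functions. Then $\frac{d}{dt}\big|_{t=0^+}F(te)=h_{\mathcal C}(e)/\eps_{n-1}$ for all $e\in\R^n$. Hence the origin is a Santal\'o point if and only if $0\in\mathcal C$.
\end{theorem}

The paper is organized as follows. Section \ref{sec:back} fixes notation, and Section \ref{sec:unique} contains the short proofs of Theorems \ref{th:unique} and \ref{th:variation}. The rest is devoted to Theorem \ref{th:main}. The strategy is to round off $K$ and $K^\circ$ simultaneously, by averaging each of them with a ball. In Section \ref{sec:transport} we improve Fathi's symmetrized Talagrand inequality \cite{Fat18} for measures with equal means and covariances. In Section \ref{sec:position} we deduce that, in a suitable affine position, the rounded bodies still satisfy the Blaschke-Santal\'o inequality, with a deficit $D$ that controls their distance to the ball. In Section \ref{sec:proof} we show that the area of the rounded pair falls short of the Euclidean value by an amount of order $D$, whereas rounding can only lose a small fraction of $D$.

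\section{Background on the Holmes-Thompson area}\label{sec:back}

We refer to \cite{Sch14} for convex geometry. The letter $C$ denotes absolute constants, which may change from line to line.

\subsection{The area as a mixed volume}
The polar of $K\cap u^\perp$ in $u^\perp$ is $\pi_uK^\circ$, so that
\begin{equation}\label{eq:def}
\area_K(\partial B)=\frac1{\eps_{n-1}}\int_{\Sp}|\pi_uK^\circ|\,dS_B(u).
\end{equation}
This quantity is unchanged when the same invertible linear map is applied to $K$ and $B$. Set
\[
v(K)=\frac{|K|}{\eps_n},\qquad a(K,L)=\frac1{2n\eps_n\eps_{n-1}}\iint|\langle u,w\rangle|\,dS_K(u)\,dS_L(w).
\]
Then $a(\BB,\BB)=1$, and Cauchy's formula $|\pi_uL|=h_{\Pi L}(u)=\frac12\int|\langle u,w\rangle|\,dS_L(w)$ gives
\[
\area_K(\partial B)=n\eps_n\,a(B,K^\circ).
\]
The symmetric function $a(K,L)$ is a constant multiple of the mixed volume $V(K[n-1],\Pi L)$. Hence, in each variable, $a^{1/(n-1)}$ is increasing and is concave under Minkowski combinations \cite[Theorem 7.4.5]{Sch14}. The number $a(K,\BB)$ is the normalized Euclidean surface area of $K$. The isoperimetric inequality and the concavity of $r\mapsto v(K+r\BB)^{1/n}$ give
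\begin{equation}\label{eq:iso}
a(K,\BB)\ge v(K)^{\frac{n-1}n},\qquad v((1-s)K+s\BB)\le v(K)\Big(1-s+s\frac{a(K,\BB)}{v(K)}\Big)^n .
\end{equation}

\subsection{A probabilistic formula}
Let $\gamma$ be the standard Gaussian measure. If $0\in\inter K$, define
\[
u_K(x)=\tfrac12\|x\|_K^2-\tfrac12|x|^2,\qquad \mu_K=e^{-u_K}\gamma/v(K).
\]
This is a log-concave probability measure. If $X\sim\mu_K$, then $X=R\bar X$, where $R=\|X\|_K$ has the $\chi_n$ distribution and is independent of $\bar X$, which is distributed according to the cone measure of $\partial K$. Put $X^*=\nabla\|\cdot\|_K(\bar X)\in\partial K^\circ$. For $Y\sim\mu_L$ independent of $X$ we have
\begin{equation}\label{eq:prob}
a(K,L)=v(K)v(L)\,\frac{\E|\langle X^*,Y^*\rangle|}{c_n},\qquad c_n=\E|\langle\Theta,\Theta'\rangle|\ge\sqrt{\frac2{\pi n}},
\end{equation}
where $\Theta,\Theta'$ are independent and uniform on $\Sp$.

\begin{lemma}\label{lem:apriori}
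If $\min_x\area_{K-x}(\partial K)\ge n\eps_n$, then $v(K)v((K-x)^\circ)\ge n^{-2}$ for all $x\in\inter K$.
\end{lemma}

\begin{proof}
It suffices to treat the classical Santal\'o point, which we take as origin. Then $L=K^\circ$ has centroid $0$, so $-L\subset nL$ and $|\langle X^*,Y^*\rangle|\le n$. Since $c_n\ge1/n$, formula \eqref{eq:prob} gives $1\le a(K,L)\le n^2v(K)v(L)$.
\end{proof}

\section{Uniqueness and first variation}\label{sec:unique}

\begin{proof}[Proof of Theorem \ref{th:unique}]
Let $e$ be a unit vector. The polar of $\pi_e(K-x)$ in $e^\perp$ is $(K-x)^\circ\cap e^\perp$. Projecting this section onto $u^\perp$ gives
\[
|\pi_u(K-x)^\circ|\ge|\langle u,e\rangle|\,|(\pi_eK-\pi_ex)^\circ| .
\]
Equality holds if $\pi_e$ maps $K\cap(x+u^\perp)$ onto $\pi_eK$, since this map has Jacobian $|\langle u,e\rangle|$. By \eqref{eq:def},
\begin{equation}\label{eq:lower}
F(x)\ge\frac{2|\pi_eB|}{\eps_{n-1}}\,|(\pi_eK-\pi_ex)^\circ|,
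\end{equation}
with equality at every $x$ where the identities in (ii) hold. So (i) and (ii) are sufficient.

Conversely, let $x_1\ne x_2$ be minimizers, with midpoint $x_0$. The function $|\pi_u(K-x)^\circ|$ is continuous in $(u,x)$ and convex in $x$. If it is affine on a segment, then the section $(K-x)\cap u^\perp$ is constant along that segment \cite[Lemmas 3.2 and 3.3]{BST}. Since $F$ is constant on $[x_1,x_2]$, for each $u\in\supp S_B$ the section $C_u=(K-x)\cap u^\perp$ does not depend on $x\in[x_1,x_2]$. This forces $\langle u,e\rangle\neq0$. Every $2$-plane meets $u^\perp$ nontrivially, so the convex set of minimizers has dimension at most one.

If $y$ is in the relative boundary of $C_u$, then $x_0+y\in\partial K$ is the midpoint of the segment $[x_1,x_2]+y\subset K$. The supporting hyperplanes of $K$ at this point are therefore parallel to $e$. So $\pi_e$ maps the relative boundary of $x_0+C_u$ into that of $\pi_eK$, and (ii) follows.

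Consequently $K$ contains the part of the cylinder $K+\R e$ lying between $x_1+u^\perp$ and $x_2+u^\perp$. As $|\langle u,e\rangle|$ is bounded away from zero on $\supp S_B$, the identities in (ii) hold for all $x$ near $x_0$. Then \eqref{eq:lower} is an equality near $x_0$, which gives (i). Finally, the lateral boundary of this piece of cylinder shows that $S_K(e^\perp\cap\Sp)>0$, while $\supp S_B$ misses $e^\perp$. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:variation}]
By the symmetry of $a$, we have $\eps_{n-1}F(x)=\int h_{\Pi B}\,dS_{(K-x)^\circ}$. The body $(K-x)^\circ$ has gauge $h-\langle\cdot,x\rangle$. Parametrizing its boundary radially, we obtain
\[
\eps_{n-1}F(x)=\int_{\Sp}\frac{h_{\Pi B}(\nabla h(\theta)-x)}{(h(\theta)-\langle\theta,x\rangle)^n}\,d\theta .
\]
Near $x=0$ the integrand is Lipschitz in $x$, uniformly in $\theta$, so one-sided derivatives may be taken under the integral. This gives the formula. The last assertion follows from the convexity of $F$.
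\end{proof}

\section{An improved transport inequality}\label{sec:transport}

Let $H(\mu)$ and $I(\mu)$ be the entropy and the Fisher information of $\mu$ relative to $\gamma$, and let $W_2$ be the quadratic Wasserstein distance. For a pair $(\mu,\nu)$ we write
\[
\HH=H(\mu)+H(\nu),\qquad\II=I(\mu)+I(\nu),\qquad\Delta=\HH-\tfrac12W_2^2(\mu,\nu).
\]
Fathi \cite{Fat18} proved that $\Delta\ge0$ for centered measures with finite second moments. By translation, it follows that
\begin{equation}\label{eq:fathi}
\Delta(\mu,\nu)\ge\langle m_\mu,m_\nu\rangle
\end{equation}
for measures with means $m_\mu$ and $m_\nu$.

\begin{proposition}\label{prop:tal}
Let $\mu,\nu$ be log-concave probability measures on $\R^n$, with positive densities of Gaussian decay, the same mean and the same covariance matrix $\Sigma$. Let $P\ge1$ be an upper bound for their Poincar\'e constants. Then
\[
\mathrm{(a)}\quad\|\Sigma\|_\op\le C(1+\Delta),\qquad\qquad\mathrm{(b)}\quad\HH\le CP^9\Delta .
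\]
\end{proposition}

Part (b) is a two-measure analogue of a theorem of Mikulincer \cite{Mik21}. Its proof combines the time-reversal coupling of Courtade, Fathi and Mikulincer \cite{CFM} with differential inequalities for the F\"ollmer process of the kind used in \cite{EM20,Mik21}.

Centering the two measures lowers $\HH$ and $\Delta$ by the same amount, so we assume that they are centered.

\subsection{Proof of (a)}
Let $e$ be a unit eigenvector of $\Sigma$ with eigenvalue $\lambda=\|\Sigma\|_\op$. Let $g(x)=\langle x,e\rangle/\sqrt\lambda$, and let $g_r$ be $g$ truncated at the levels $\pm r$. By log-concavity, $g$ has bounded fourth moment. So there is an absolute constant $r$ for which $g-g_r$ has $L^2$ norm at most $1/4$ under both measures.

Put $\chi=(g_r-\int g_r\,d\mu)/(2r)$, so that $\mu_\pm=(1\pm\chi)\mu$ are probability measures. Their means are $\pm m$, where $|2rm-\sqrt\lambda\,e|\le\sqrt\lambda/4$. Moreover $\frac12(H(\mu_+)+H(\mu_-))\le H(\mu)+\log2$. Define $\nu_\pm$ in the same way, with means $\pm m'$. The convexity of $W_2^2$ and \eqref{eq:fathi} give
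\[
\Delta+2\log2\ge\tfrac12\big(\Delta(\mu_+,\nu_+)+\Delta(\mu_-,\nu_-)\big)\ge\langle m,m'\rangle\ge\frac{7\lambda}{64r^2}.\qquad\square
\]

\subsection{The F\"ollmer process}
We recall some standard facts; see \cite{Leh13,EM20,Mik21}. Let $(\beta_t)_{t\in[0,1]}$ be a Brownian motion with filtration $\mathcal F_t$. Let $f=d\mu/d\gamma$, let $G$ be a standard Gaussian vector, and put $\Phi(t,x)=\log\E f(x+\sqrt{1-t}\,G)$. The equation
\[
dX_t=d\beta_t+b_t\,dt,\qquad b_t=\nabla\Phi(t,X_t),\qquad X_0=0,
\]
has a strong solution, with $X_1\sim\mu$. The law of $X_t$ is that of $tX_1+\sqrt{t(1-t)}\,G$, with $G$ independent of $X_1$. With $N_t=\nabla^2\Phi(t,X_t)$ we have
\[
b_t=\int_0^tN_s\,d\beta_s,\qquad N_0=\Sigma-\mathrm{Id},\qquad-\frac{\mathrm{Id}}{1-t}\le N_t\le\frac{\mathrm{Id}}t ,
\]
where the upper bound uses log-concavity. The process $N_t+\int_0^tN_s^2\,ds$ is a martingale. Let $\|\cdot\|$ be the Hilbert-Schmidt norm, and set
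\[
J(t)=\E|b_t|^2=\int_0^t\E\|N_s\|^2ds,\qquad U=X_1-\beta_1=\int_0^1(1-t)N_t\,d\beta_t .
\]
Then
\[
2H(\mu)=\int_0^1J(t)\,dt=\int_0^1(1-t)\,\E\|N_t\|^2dt,\qquad\text{so that}\qquad J(t)\le\frac{2H(\mu)}{1-t}.
\]
For a random matrix we write $\Var N=\E\|N-\E N\|^2$, and we put
\[
A_t=\E N_t,\qquad V(s,t)=\Var\E[N_t\,|\,\mathcal F_s].
\]
Following \cite{CFM}, we build the process of $\nu$ on the reversed Brownian motion $\hat\beta_t=\beta_1-\beta_{1-t}$, and we mark the corresponding objects with a hat. Since $\hat\beta_1=\beta_1$, we have $W_2^2(\mu,\nu)\le\E|U-\hat U|^2$.

\begin{lemma}\label{lem:chaos}
\[
2\Delta\ge\int_0^1t(1-t)\|A_t+\hat A_{1-t}\|^2dt+\iint_{0<s<t<1}(1-t)\big(V(s,t)+\hat V(s,t)\big)\,ds\,dt .
\]
\end{lemma}

\begin{proof}
Expand $U$ and $\hat U$ in iterated integrals of $\beta$, with tensor-valued kernels $f_k$ and $g_k$ on the simplices $\{0<t_1<\dots<t_k<1\}$, $k\ge1$. The kernels of $(1-t)N_t$ are the $f_k(\cdot,t)$. Therefore
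\[
2H(\mu)=\sum_k\int\frac{|f_k|^2}{1-t_k},\qquad\iint_{s<t}(1-t)V(s,t)=\sum_{k\ge2}\int(t_k-t_{k-1})\frac{|f_k|^2}{1-t_k}.
\]
By time reversal, the same formulas hold for $\nu$ with $g_k$, $t_1$, $t_2-t_1$ in place of $f_k$, $1-t_k$, $t_k-t_{k-1}$. Hence
\[
2\Delta\ge\sum_k\int\Big(\frac{|f_k|^2}{1-t_k}+\frac{|g_k|^2}{t_1}-|f_k-g_k|^2\Big).
\]
For $k=1$ we have $f_1(t)=(1-t)A_t$ and $g_1(t)=t\hat A_{1-t}$, and the integrand equals $t(1-t)\|A_t+\hat A_{1-t}\|^2$. For $k\ge2$, the Cauchy-Schwarz inequality shows that the integrand is at least
\[
(t_k-t_1)\Big(\frac{|f_k|^2}{1-t_k}+\frac{|g_k|^2}{t_1}\Big).
\]
The lemma follows.
\end{proof}

\subsection{Proof of (b)}
Set $\VV=\int_0^{3/4}(\Var N_s+\Var\hat N_s)\,ds$, and let $0<\eta\le1/10$.

\emph{Step 1: the variances.} The Poincar\'e constant of $X_t$ is at most $t(1+Pt)$, and $\E b_t=0$. So $J\le t(1+Pt)J'$, which means that $J(t)(1+Pt)/t$ is nondecreasing. Thus
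\[
\int_0^\eta\Var N_s\,ds\le J(\eta)\le\eta(2+P)J(1/2)\le12\eta PH(\mu).
\]
Now let $h=\eta^{3/2}$, $s\in[\eta,3/4]$ and $t\in[s,s+h]$. We have $N_s=\E[N_t+\int_s^tN_r^2\,dr\,|\,\mathcal F_s]$, and $\|N_r\|_\op\le1/\eta$ for $r\in[\eta,4/5]$. Hence
\[
\Var N_s\le2V(s,t)+2h\eta^{-2}\big(J(s+h)-J(s)\big).
\]
Average over $t$ and integrate over $s$. The last term contributes at most $2h^2\eta^{-2}J(4/5)\le20\eta H(\mu)$. The same holds for $\nu$, so Lemma \ref{lem:chaos} gives
\begin{equation}\label{eq:var}
\VV\le C\big(\eta^{-3/2}\Delta+\eta P\HH\big).
\end{equation}

\emph{Step 2: the means.} We work on $[0,3/4]$. We have $A_t'=-A_t^2-M_t$, where $M_t=\E(N_t-A_t)^2\ge0$ has trace $\Var N_t$. The solution of $\bar A'=-\bar A^2$ with the same initial value is $\bar A_t=N_0(\mathrm{Id}+tN_0)^{-1}$. The difference $d_t=\bar A_t-A_t$ satisfies
\[
d'=-\tfrac12(Sd+dS)+M,\qquad d_0=0,\qquad\text{where }S=\bar A+A\ge-8\,\mathrm{Id}.
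\]
Variation of constants shows that $d_t\ge0$, and then Gronwall's lemma gives $\tr d_t\le C\VV$. As $\Sigma\le P\,\mathrm{Id}$, we also have $\|d_t\|_\op\le P+4$. Therefore $\|d_t\|^2\le CP\VV$.

Because the covariances agree, the same bound holds for $\bar A_t-\hat A_t$, with the \emph{same} matrix $\bar A_t$. The eigenvalues $x$ of $N_0$ lie in $(-1,P-1]$, so $0<1+tx\le P$. For $t\in[1/4,3/4]$ we deduce
\[
\|N_0\|\le P\|\bar A_t+\bar A_{1-t}\|\le P\|A_t+\hat A_{1-t}\|+CP\sqrt{P\VV}.
\]
Lemma \ref{lem:chaos} now gives $\|N_0\|^2\le CP^3(\Delta+\VV)$. Since $\|A_t\|\le4\|N_0\|+\|d_t\|$ on $[0,3/4]$, and likewise for $\hat A_t$, we get
\begin{equation}\label{eq:mean}
J(3/4)+\hat J(3/4)\le CP^3(\Delta+\VV).
\end{equation}

\emph{Step 3: conclusion.} We have $\E|U|^2=\int_0^1(1-t)^2\E\|N_t\|^2dt\le J(3/4)+\frac12H(\mu)$, and likewise for $\hat U$. Hence
\[
\HH\le\Delta+\E|U|^2+\E|\hat U|^2\le\Delta+J(3/4)+\hat J(3/4)+\tfrac12\HH .
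\]
By \eqref{eq:var} and \eqref{eq:mean}, it follows that $\HH\le CP^3(\eta^{-3/2}\Delta+\eta P\HH)$. Taking for $\eta$ a small absolute multiple of $P^{-4}$ proves (b). \hfill$\square$

\section{Rounding a body and its polar}\label{sec:position}

Let $0\in\inter K$ and $L=K^\circ$. For $0\le t<1$, define the Firey mean $K_t$ of $K$ and $\BB$ by
\[
h_{K_t}^2=(1-t)h_K^2+t|\cdot|^2,
\]
and define $L_t$ in the same way. Put
\[
D(t)=-\log\big(v(K_t)v(L_t)\big).
\]
In this section and the next, $\HH$, $\II$ and $\Delta$ refer to the pair $(\mu_{K_t},\mu_{L_t})$ unless stated otherwise. Since $K_t\supset(1-t)K+t\BB$, the Brunn-Minkowski inequality gives
\begin{equation}\label{eq:BM}
D(t)\le(1-t)D(0).
\end{equation}

\subsection{The volume deficit}
Write $u=u_K$ and $w=u_L$. Polarity gives
\begin{equation}\label{eq:polar}
u(x)+w(y)\ge-\tfrac12|x-y|^2 .
\end{equation}
For $t>0$ let $Q_tu(x)=\min_{x'}\big(u(x')+|x-x'|^2/(2t)\big)$. The minimizer $x'$ is unique. Taking the Legendre transform of $\frac12h_{K_t}^2$, we find
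\begin{equation}\label{eq:HL}
u_{K_t}=(1-t)Q_tu,\qquad\nabla u_{K_t}(x)=\frac{1-t}t(x-x').
\end{equation}
If $(X,Y)$ is an optimal coupling of $\mu_{K_t}$ and $\mu_{L_t}$, the definition of entropy gives
\begin{equation}\label{eq:D}
D(t)=\HH+\E u_{K_t}(X)+\E u_{L_t}(Y).
\end{equation}
For $t=0$, this and \eqref{eq:polar} show that $D(0)\ge\Delta$, which is the link between \eqref{eq:fathi} and the Blaschke-Santal\'o inequality used in \cite{Fat18}. The next lemma extends this to $t>0$.

\begin{lemma}\label{lem:key}
Let $0<t\le1/20$ and $D=D(t)$. Assume that $\Delta\ge10t\HH$. Then
\[
\Delta\le2D,\qquad\HH\le D/t,\qquad\II\le4D/t,
\]
and for $0<\sigma\le s\le t$,
\begin{equation}\label{eq:back}
-\log\left(\int e^{-(1-s)Q_\sigma u}\,d\gamma\int e^{-(1-s)Q_\sigma w}\,d\gamma\right)\le6\,\frac t\sigma\,D .
\end{equation}
In particular, $D(s)\le6tD/s$ for $0<s\le t$.
\end{lemma}

\begin{proof}
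Let $X'$ and $Y'$ be the minimizers in $Q_tu(X)$ and $Q_tw(Y)$. Put
\[
\rho=\E|X-X'|^2+\E|Y-Y'|^2,\qquad E=\E u(X')+\E w(Y').
\]
By \eqref{eq:HL} and \eqref{eq:D},
\[
\II=\frac{(1-t)^2}{t^2}\rho,\qquad D=t\HH+(1-t)\Big(\HH+E+\frac\rho{2t}\Big).
\]
By \eqref{eq:polar} and the Cauchy-Schwarz inequality with weights $1-4t$, $2t$, $2t$,
\[
E\ge-\tfrac12\E|X'-Y'|^2\ge-\frac{\HH-\Delta}{1-4t}-\frac\rho{4t}.
\]
Hence $\HH+E+\rho/(4t)\ge\Delta-4t\HH\ge\frac35\Delta$, and so
\[
D\ge t\HH+\frac\Delta2+\frac{1-t}{4t}\rho .
\]
This proves the first three bounds, and also $\rho\le5tD$. The formula for $D$ gives $\HH+E\le2D$.

Finally, we use the Gibbs inequality $-\log\int e^{-\varphi}d\gamma\le H(\mu)+\int\varphi\,d\mu$ with $\mu=\mu_{K_t}$ and $\mu=\mu_{L_t}$, and we take $X'$, $Y'$ as competitors in $Q_\sigma$. The left side of \eqref{eq:back} is then at most
\[
s\HH+(1-s)\Big(\HH+E+\frac\rho{2\sigma}\Big)\le3D+\frac{5t}{2\sigma}D.\qedhere
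\]
\end{proof}

\subsection{A balanced position}
Let $\cen(M)$ and $\Cov(M)$ be the mean and the covariance of the uniform measure on a body $M$. We say that $K$ is \emph{$t$-balanced} if $K_t$ and $L_t$ have the same $\cen$ and the same $\Cov$. The first and second moments of $\mu_M$ are dimensional multiples of those of $M$. So in this case $\mu_{K_t}$ and $\mu_{L_t}$ have the same mean and the same covariance.

Given a convex body $K$, let $\mathcal P$ be the set of pairs $p=(z,T)$ with $z\in\inter K$ and $T$ symmetric and positive definite. Put $K^p=T(K-z)$ and $L^p=(K^p)^\circ$.

\begin{lemma}\label{lem:degree}
Let $0<t_*\le1/2$. There is a connected set $\Gamma\subset\mathcal P\times[0,t_*]$, meeting both $\{t=0\}$ and $\{t=t_*\}$, such that $K^p$ is $t$-balanced for all $(p,t)\in\Gamma$.
\end{lemma}

\begin{proof}
For $t\in[0,t_*]$ and $\lambda\in[0,1]$, consider the continuous map
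\[
\Psi_{t,\lambda}(p)=\big(\cen(L^p_t)-\lambda\cen(K^p_t),\ \Cov(K^p_t)-\Cov(L^p_t)\big).
\]
We first bound its zeros. Recall from \cite[Theorem 4.1]{KLS} that
\[
\Cov(M)^{1/2}\BB\subset M-\cen(M)\subset(n+1)\Cov(M)^{1/2}\BB .
\]
At a zero, let $\ell^2$ be the largest eigenvalue of the common covariance. Choose a unit eigenvector $e$ for it with $\langle e,\cen(K^p_t)\rangle\ge0$. The points
\[
x=\cen(K^p_t)+\ell e\in K^p_t,\qquad y=\cen(L^p_t)+\ell e\in L^p_t
\]
satisfy $\langle x,y\rangle\ge\ell^2$. Both bodies contain the origin, so they lie in $2(n+1)\ell\,\BB$. As $K^p_t\subset K^p+\BB$ and $L^p_t\subset L^p+\BB$, we also have
\[
\langle x,y\rangle\le2+|x|+|y|\le2+4(n+1)\ell .
\]
Thus $\ell$ is bounded in terms of $n$, and so are $K^p\subset2K^p_t$ and its polar $L^p\subset2L^p_t$. This confines $p$ to a compact subset of $\mathcal P$ independent of $(t,\lambda)$.

The map $\Psi_{0,0}$ is smooth and has exactly one zero. Indeed, $z$ must be the classical Santal\'o point of $K$, and $T^2$ must be the unique positive definite solution of $T^2\Cov(K)T^2=\Cov((K-z)^\circ)$. At this zero the differential is block triangular. The first diagonal block is a positive multiple of $T^{-1}$ times the Hessian of $|(K-z)^\circ|$, and this Hessian is positive definite. The second is
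\[
\dot T\mapsto S\Cov(K^p)+\Cov(K^p)S,\qquad\text{where }S=\dot TT^{-1}+T^{-1}\dot T .
\]
Both blocks are invertible. So $\Psi_{0,0}$ has degree $\pm1$, and by homotopy so does $\Psi_{0,1}$. The Leray-Schauder continuation theorem \cite{LS34} states that a homotopy with compact zero set and nonzero degree has a connected set of zeros joining its two ends. We apply it to $t\mapsto\Psi_{t,1}$.
\end{proof}

\begin{proposition}\label{prop:position}
Let $n$ be large enough and $t_*=n^{-1/4}$. Suppose that $v(K)v((K-x)^\circ)\ge n^{-2}$ for all $x\in\inter K$. Then some affine image $K^p$ satisfies the hypothesis of Lemma \ref{lem:key} with $t=t_*$.
\end{proposition}

\begin{proof}
For $(p,t)\in\Gamma$, let $\Sigma$ be the common covariance of $\mu_{K^p_t}$ and $\mu_{L^p_t}$. It depends continuously on $(p,t)$. By the hypothesis and \eqref{eq:BM}, we have $D(t)\le2\log n$ on $\Gamma$.

Suppose that $\|\Sigma\|_\op\le\log^2n$ at some point of $\Gamma$. Klartag \cite{Kla23} proved that a log-concave measure on $\R^n$ with covariance $\Sigma$ has Poincar\'e constant at most $C\|\Sigma\|_\op\log n$. So Proposition \ref{prop:tal}(b) gives $\HH\le C(\log n)^{27}\Delta$, and hence $\Delta\ge10t_*\HH$ for large $n$. Lemma \ref{lem:key}, or the bound $\Delta\le D(0)$ if $t=0$, then yields $\Delta\le4\log n$. By Proposition \ref{prop:tal}(a),
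\[
\|\Sigma\|_\op\le C\log n<\log^2n .
\]
Thus $\|\Sigma\|_\op$ never takes the value $\log^2n$ on $\Gamma$. At $t=0$ we always have $\Delta\le D(0)\le2\log n$, so $\|\Sigma\|_\op<\log^2n$ there. By connectedness this inequality holds on all of $\Gamma$. In particular $\Delta\ge10t_*\HH$ at the points of $\Gamma$ with $t=t_*$.
\end{proof}

\section{Proof of the inequality}\label{sec:proof}

\subsection{Technical lemmas}
The first lemma bounds the area from above.

\begin{lemma}\label{lem:upper}
Let $n\ge3$, and let $M,N$ be convex bodies with the origin in their interiors. Put $D=-\log(v(M)v(N))$, and let $\HH,\II$ refer to $(\mu_M,\mu_N)$. Then
\[
a(M,N)\le e^{-D}\Big(1+\frac Dn+C\,\frac{\HH+\II}{\sqrt n}\Big).
\]
\end{lemma}

\begin{proof}
Let $X=R\bar X\sim\mu_M$. Since $\E R^2=n$ and $\langle X^*,\bar X\rangle=1$, we have
\[
I(\mu_M)=n\,\E|X^*-\bar X|^2=n\big(\E|X^*|^2+\E|\bar X|^2-2\big),\qquad H(\mu_M)=\frac n2\big(\E|\bar X|^2-1\big)-\log v(M).
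\]
Consequently,
\begin{equation}\label{eq:second}
\E|X^*|^2-1\le\big(I(\mu_M)-2\log v(M)\big)/n .
\end{equation}
Let $r=|\bar X|$. The component of $X^*$ along $\bar X/r$ is $1/r$, and $|1/r-1|\le|1/r-r|$. So $|X^*-\bar X/r|\le|X^*-\bar X|$.

The entropy of the law of $\bar X/r=X/|X|$ relative to the uniform measure is at most $H(\mu_M)$. Talagrand's inequality on $\Sp$, which reads $W_2^2\le2H/(n-2)$ \cite{OV00}, therefore lets us couple $\bar X$ with a uniform vector $\Theta$ so that
\[
X^*=\Theta+Z,\qquad\E|Z|^2\le C\big(H(\mu_M)+I(\mu_M)\big)/n .
\]
Write $Y^*=\Theta'+Z'$ in the same way for $N$, with $(\Theta',Z')$ independent of $(\Theta,Z)$.

Put $p=\langle\Theta,\Theta'\rangle$, $q_1=\langle Z,\Theta'\rangle$ and $q_2=\langle\Theta,Z'\rangle$. The elementary inequality $|p+q|\le|p|+q\sgn p+2(|q|-|p|)_+$ gives
\[
|\langle X^*,Y^*\rangle|\le|p|+\sum_{i=1}^2\Big(q_i\sgn p+2\big(|q_i|-\tfrac12|p|\big)_+\Big)+3|Z||Z'| .
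\]
We estimate the terms with $i=1$ by averaging over $\Theta'$ first. The case $i=2$ is symmetric. We have
\[
\E_{\Theta'}(q_1\sgn p)=c_n\langle Z,\Theta\rangle\le\frac{c_n}2\big(|X^*|^2-1\big),\qquad\E_{\Theta'}\big(|q_1|-\tfrac12|p|\big)_+\le Cc_n|Z|^2 .
\]
The second bound is clear if $|Z|>1/4$, since $\E_{\Theta'}|q_1|=c_n|Z|$. If $|Z|\le1/4$, use homogeneity to replace $\Theta'$ by a standard Gaussian vector. The average is then at most
\[
c_n\sqrt{\pi/2}\;\E\big(|Z||g_2|-|g_1|/4\big)_+\le2c_n|Z|^2,
\]
where $g_1,g_2$ are independent standard normal variables.

Adding these estimates and using \eqref{eq:second} for $M$ and $N$, we obtain
\[
\frac{\E|\langle X^*,Y^*\rangle|}{c_n}\le1+\frac Dn+\frac{\II}{2n}+C\sqrt n\,\big(\E|Z|^2+\E|Z'|^2\big).
\]
The lemma follows from \eqref{eq:prob}.
\end{proof}

The second lemma compares Minkowski means with the operators $Q_\sigma$.

\begin{lemma}\label{lem:mink}
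Let $0<s<1$, $0<\sigma\le s^2/2$ and $M=(1-s)K+s\BB$. Then $u_M\le(1-s)Q_\sigma u_K$.
\end{lemma}

\begin{proof}
Let $\lambda=(1-s)/(1-\sigma)\in(0,1)$. By \eqref{eq:HL}, the claim is that $\|x\|_M^2\le\lambda\|x\|_{K_\sigma}^2+(1-\lambda)|x|^2$. Choose a unit vector $e$ with $\|x\|_M=\langle x,e\rangle/h_M(e)$, and set
\[
h=h_K(e),\qquad k=h_M(e)=(1-s)h+s,\qquad q=h_{K_\sigma}(e)^2=(1-\sigma)h^2+\sigma .
\]
As $\|x\|_{K_\sigma}^2\ge\langle x,e\rangle^2/q$ and $|x|\ge\langle x,e\rangle$, it suffices to prove $k^{-2}-1\le\lambda(q^{-1}-1)$. With $m=h+k+hk\ge s$, we compute
\[
\lambda(q^{-1}-1)-(k^{-2}-1)=\frac{(1-s)(h-1)^2}{qk^2}\big(sm-\sigma(1+m)\big).
\]
This is nonnegative, because $m/(1+m)\ge s/2$.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
For an ellipsoid the minimum is attained at the center, by convexity and symmetry, and it equals $n\eps_n$. So let $n$ be large and suppose that
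\[
\min_x\area_{K-x}(\partial K)\ge n\eps_n .
\]
We must show that $K$ is an ellipsoid.

Put $t=n^{-1/4}$. By Lemma \ref{lem:apriori} and Proposition \ref{prop:position}, we may replace $K$ by an affine image for which Lemma \ref{lem:key} applies. With $L=K^\circ$ and $D=D(t)$, we then have
\[
a(K,L)\ge1,\qquad D(0)\le2\log n,\qquad0\le D\le2\log n .
\]
Set $\Lambda(s)=a(K_s,L_s)^{1/(n-1)}$. We estimate $\Lambda(t)$ from both sides.

\emph{Step 1: the upper bound.} By Lemmas \ref{lem:key} and \ref{lem:upper},
\[
\log a(K_t,L_t)\le-D+\frac Dn+\frac{CD}{t\sqrt n}\le-\frac D2 .
\]
Hence
\begin{equation}\label{eq:up}
1-\Lambda(t)\ge\frac D{4n}.
\end{equation}

\emph{Step 2: the loss in one step of rounding.} Let
\[
\xi_s=a(K_s,\BB)^{1/(n-1)},\qquad\zeta_s=a(L_s,\BB)^{1/(n-1)},\qquad\ell(s)=(2-\xi_s-\zeta_s)_+ .
\]
The isoperimetric inequality in \eqref{eq:iso} gives $\xi_s+\zeta_s\ge2e^{-D(s)/(2n)}$. So
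\begin{equation}\label{eq:ell}
\ell(s)\le D(s)_+/n .
\end{equation}
For $s<s'$ and $\tau=(s'-s)/(1-s)$ we have $K_{s'}\supset(1-\tau)K_s+\tau\BB$, and similarly for $L$. The monotonicity and concavity of $a^{1/(n-1)}$ in each variable yield
\[
\Lambda(s')\ge(1-\tau)^2\Lambda(s)+\tau(1-\tau)(\xi_s+\zeta_s)+\tau^2 .
\]
Therefore
\begin{equation}\label{eq:step}
(1-\Lambda(s'))_+\le(1-\Lambda(s))_++\tau\ell(s).
\end{equation}
If $0<s\le t/2$ and $s'=2s$, then $\tau\le2s$. Lemma \ref{lem:key} and \eqref{eq:ell} then give $\tau\ell(s)\le12tD/n$.

\emph{Step 3: the first step.} Let $j=\lceil9\log_2n\rceil$ and $\sigma=2^{-j}t\le n^{-9}$. We claim that also
\begin{equation}\label{eq:first}
\sigma\ell(0)\le12tD/n .
\end{equation}
We may assume that $\xi_0+\zeta_0<2$. Put $\delta=D(0)$, $x=v(K)^{1/n}\le\xi_0$ and $y=v(L)^{1/n}\le\zeta_0$. Then $x+y<2$ and $xy=e^{-\delta/n}$, so $\delta>0$. The ratios $\xi_0/x$ and $\zeta_0/y$ are at least $1$, and their product is at most $e^{\delta/n}$. Hence each is at most $e^{\delta/n}$, and
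\[
\frac{a(K,\BB)}{v(K)}+\frac{a(L,\BB)}{v(L)}\le e^{\delta(n-1)/n}\,\frac{x+y}{xy}\le2e^\delta\le2+2n^2\delta .
\]
Take $s=n^{-4}$. The second inequality in \eqref{eq:iso} gives
\[
-\log\Big(v((1-s)K+s\BB)\,v((1-s)L+s\BB)\Big)\ge\delta-2n^3s\delta\ge\delta/2 .
\]
On the other hand, $\sigma\le s^2/2$ and $v(M)=\int e^{-u_M}d\gamma$ for every body $M$ with $0\in\inter M$. So Lemma \ref{lem:mink} and \eqref{eq:back} show that the left side is at most $6tD/\sigma$. Thus $\sigma\delta\le12tD$, and \eqref{eq:first} follows from \eqref{eq:ell}.

\emph{Step 4: conclusion.} Apply \eqref{eq:step} along the sequence $0,\sigma,2\sigma,\dots,2^j\sigma=t$, starting from $\Lambda(0)\ge1$. Together with \eqref{eq:up}, this gives
\[
\frac D{4n}\le1-\Lambda(t)\le\frac{12(j+1)t}n\,D .
\]
For large $n$ we have $48(j+1)t<1$, so $D=0$. By Lemma \ref{lem:key}, $\HH=0$. Then $\mu_{K_t}=\gamma$, so $K_t=\BB$ and $K=\BB$. The original body is therefore an ellipsoid. \hfill$\square$

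\begin{remark}\label{rem:cyl}
Let $K=\BB^{n-1}\times[-1,1]$, whose Santal\'o point is the origin. Each of its two ends has Holmes-Thompson area $\eps_{n-1}$. Its lateral boundary has Euclidean area $2(n-1)\eps_{n-1}$, and the polars of the corresponding central sections are double cones of volume $2\eps_{n-2}/(n-1)$. Hence
\[
\area_K(\partial K)=2\eps_{n-1}+4\eps_{n-2}.
\]
This exceeds $n\eps_n=2\pi\eps_{n-2}$ exactly when $\eps_{n-1}/\eps_{n-2}>\pi-2$. For $n=2,\dots,6$ this decreasing ratio equals $2$, $\pi/2$, $4/3$, $3\pi/8$, $16/15$. So the cylinder violates the inequality precisely for $2\le n\le5$, and necessarily $n_0\ge6$.
\end{remark}

\begin{thebibliography}{Leh13}
\bibitem[AT04]{AT04} J.~C. \'Alvarez Paiva and A.~C. Thompson, \emph{Volumes on normed and Finsler spaces}, MSRI Publications 50 (2004), 1--48.
\bibitem[BST20]{BST} F. Balacheff, G. Solanes and K. Tzanev, \emph{The Santal\'o point for the Holmes-Thompson boundary area}, arXiv:2012.11440.
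\bibitem[CFM24]{CFM} T.~A. Courtade, M. Fathi and D. Mikulincer, \emph{Stochastic proof of the sharp symmetrized Talagrand inequality}, arXiv:2407.09465.
\bibitem[EM20]{EM20} R. Eldan and D. Mikulincer, \emph{Stability of the Shannon-Stam inequality via the F\"ollmer process}, Probab. Theory Related Fields 177 (2020); arXiv:1903.07140.
\bibitem[Fat18]{Fat18} M. Fathi, \emph{A sharp symmetrized form of Talagrand's transport-entropy inequality for the Gaussian measure}, Electron. Commun. Probab. 23 (2018); arXiv:1806.06389.
\bibitem[HT79]{HT79} R.~D. Holmes and A.~C. Thompson, \emph{$n$-dimensional area and content in Minkowski spaces}, Pacific J. Math. 85 (1979), 77--110.
\bibitem[KLS95]{KLS} R. Kannan, L. Lov\'asz and M. Simonovits, \emph{Isoperimetric problems for convex bodies and a localization lemma}, Discrete Comput. Geom. 13 (1995), 541--559.
\bibitem[Kla23]{Kla23} B. Klartag, \emph{Logarithmic bounds for isoperimetry and slices of convex sets}, Ars Inveniendi Analytica (2023), Paper No. 4.
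\bibitem[Leh13]{Leh13} J. Lehec, \emph{Representation formula for the entropy and functional inequalities}, Ann. Inst. Henri Poincar\'e Probab. Stat. 49 (2013), 885--899.
\bibitem[LS34]{LS34} J. Leray and J. Schauder, \emph{Topologie et \'equations fonctionnelles}, Ann. Sci. \'Ecole Norm. Sup. 51 (1934), 45--78.
\bibitem[Mik21]{Mik21} D. Mikulincer, \emph{Stability of Talagrand's Gaussian transport-entropy inequality via the F\"ollmer process}, Israel J. Math. 242 (2021); arXiv:1906.05904.
\bibitem[OV00]{OV00} F. Otto and C. Villani, \emph{Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality}, J. Funct. Anal. 173 (2000), 361--400.
\bibitem[San49]{San49} L.~A. Santal\'o, \emph{Un invariante af\'in para los cuerpos convexos del espacio de $n$ dimensiones}, Portugal. Math. 8 (1949), 155--161.
\bibitem[Sch14]{Sch14} R. Schneider, \emph{Convex bodies: the Brunn-Minkowski theory}, second edition, Cambridge University Press, 2014.
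\bibitem[Tho96]{Tho96} A.~C. Thompson, \emph{Minkowski geometry}, Cambridge University Press, 1996.
\end{thebibliography}

\end{document}
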